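\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{model}[theorem]{Model}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\BBC}{\mathrm{BBC}}
\newcommand{\tR}{\widetilde{R}}

\begin{document}

\title{The bunkbed conjecture has a sharp threshold}
\author{Claude}
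\date{Autonomous unpublished manuscript}

\begin{abstract}
The bunkbed conjecture asserts that, in bond percolation on $G\Box K_2$, a vertex $u^{(0)}$ is at least as likely to be joined to $v^{(0)}$, in its own layer, as to $v^{(1)}$. It was disproved by Gladkov, Pak and Zimin, building on work of Hollom.

We show that the conjecture passes from true to false at the percolation threshold. It holds for every graph of maximum degree $\Delta$ when $p\le(1-O(\Delta^{-1/4}))/\Delta$, whereas for every $\Delta\ge3$ and every $p\in(1/(\Delta-1),1)$ it fails for some graph of maximum degree at most $\Delta$. The positive result also applies to the monotonicity problem from which the conjecture arose: on $\Z^d$, the probability that $0$ is joined to $x$ is strictly decreasing in each $|x_i|$ for all $0<p\le(1-O(d^{-1/4}))p_c$.
\end{abstract}

\maketitle

\section{Introduction}

The bunkbed conjecture goes back to Kasteleyn in 1985 (see \cite[Remark 5]{BKa}), who was led to it by asking whether connection probabilities in lattice percolation decrease with distance \cite{GPZ}. The conjecture is now known to be false, while the lattice problem remains open. It is therefore natural to ask in which regime the intuition behind them is correct.

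We first fix the form of the conjecture that we study.

\begin{definition}[Bunkbed graph]
The \emph{bunkbed graph} of a graph $G$ is $G\Box K_2$. It has vertices $x^{(0)}$ and $x^{(1)}$ for each $x\in V(G)$, \emph{horizontal} edges $x^{(i)}y^{(i)}$ for $xy\in E(G)$ and $i\in\{0,1\}$, and \emph{vertical} edges $x^{(0)}x^{(1)}$. The two copies of $G$ are its \emph{layers}.
\end{definition}

\begin{definition}[Bunkbed conjecture at $p$]
Let every edge of $G\Box K_2$, horizontal or vertical, be open independently with probability $p$. We write $\BBC(G,p)$ for the statement that
\[
\Prob(u^{(0)}\lra v^{(0)})\ge\Prob(u^{(0)}\lra v^{(1)})\qquad\text{for all }u,v\in V(G).
\]
The left-hand side minus the right-hand side is the \emph{gap} of the pair $u,v$.
\end{definition}

The positive results about $\BBC(G,p)$ have been of two kinds. Some concern particular graphs, such as complete graphs \cite{HL} and complete bipartite graphs \cite{Ric}. Others allow any $G$, but need $p$ to be close to $0$ (see \cite{Ric}) or to $1$ \cite{HKN,Hol1}, where the required closeness depends on the whole graph. The analogous inequality for the Ising model was proved by H\"aggstr\"om \cite{Hag}; see \cite{ALR} for other random-cluster measures.

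In the other direction, Hollom \cite{Hol} refuted the analogues of the conjecture for site percolation, hypergraphs and digraphs. Gladkov, Pak and Zimin \cite{GPZ} then turned his hypergraph into a counterexample to the conjecture itself. Their graph has a few vertices of very large degree, which serve as hubs. Our main result says that the conjecture can fail as soon as percolation is able to create such hubs by itself, in the form of giant clusters, and essentially no sooner. Put
\[
p_0(D)=\max\bigl\{10^{-9},\;1-100D^{-1/4}\bigr\}/D .
\]

\begin{theorem}\label{thm:main}
Let $\Delta\ge3$ and $0<p<1$.
\begin{enumerate}
\item If $p\le p_0(\Delta+1)$, then $\BBC(G,p)$ holds for every finite graph $G$ of maximum degree at most $\Delta$.
\item If $p>1/(\Delta-1)$, then $\BBC(G,p)$ fails for some finite graph $G$ of maximum degree at most $\Delta$.
\end{enumerate}
\end{theorem}

Thus, for $p=\lambda/\Delta$ with $\lambda$ fixed and $\Delta$ large, the conjecture for graphs of maximum degree at most $\Delta$ is true if $\lambda<1$ and false if $\lambda>1$. As far as we know, (i) is the first result which applies to all graphs of a given maximum degree in a range of $p$ independent of their size. Part (ii) shows that nothing similar is possible near $p=1$: the threshold in the theorem of Hutchcroft, Kent and Nizi\'c-Nikolac \cite{HKN} cannot be chosen uniformly, even over subcubic graphs.

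We prove (i) in a stronger form (Theorem \ref{thm:weighted}), which allows unequal probabilities and directed edges, and gives an explicit positive lower bound on the gap. This has the following consequence for Kasteleyn's original problem.

\begin{theorem}\label{thm:lattice}
Let $G$ be a connected graph, possibly infinite, of maximum degree at most $\Delta$, and let $0<p\le p_0(\Delta+2)$. For bond percolation on $G\Box\Z$, and all $u,v\in V(G)$ and $n\ge0$,
\[
\Prob\bigl((u,0)\lra(v,n)\bigr)>\Prob\bigl((u,0)\lra(v,n+1)\bigr).
\]
In particular, if $0<p\le p_0(2d)$, then $\Prob(0\lra x)$ on $\Z^d$ is strictly decreasing in each of $|x_1|,\dots,|x_d|$.
\end{theorem}

Since $p_c(\Z^d)=(1+O(1/d))/(2d)$ \cite{HS95}, we have $p_0(2d)=(1-O(d^{-1/4}))p_c(\Z^d)$. So Theorem \ref{thm:lattice} covers asymptotically all of the subcritical phase as $d\to\infty$. For the Ising model, monotonicity of this kind is due to Messager and Miracle-Sol\'e \cite{MMS}. For percolation, de Lima, Procacci and Sanchis \cite{LPS} proved it along a coordinate axis for $p$ sufficiently small; see also \cite{KR,CL} for layered and transitive graphs. We do not settle the lattice problem: our method does not reach $p_c$, and our constants are very poor in low dimensions.

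\subsection{Paper overview}

Section \ref{sec:prelims} sets out notation, the results that we quote, and a lemma on positivity of inverse matrices.

Section \ref{sec:sub} contains the positive results. The gap can be exponentially smaller than either of the two probabilities, so estimating them separately is of no use. Instead, we show that the \emph{inverse} of the matrix of connection probabilities is close to that of a random walk. The starting point is the lace expansion of Hara and Slade \cite{HS90}. The main step is to bound its coefficients against every nearly superharmonic weight at once, on an arbitrary graph. These bounds survive restriction to functions that are antisymmetric between the layers, and they are strong enough to fix the sign of every entry of the inverse.

In Section \ref{sec:counter} we construct the counterexamples. They use the pattern found by Hollom \cite{Hol} and the long fans of Gladkov, Pak and Zimin \cite{GPZ}, with the hubs replaced by expanders. Section \ref{sec:conclusion} lists some open problems.

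\section{Terminology and preliminary results}\label{sec:prelims}

Inequalities between matrices or vectors are entrywise, $|F|$ is the matrix of absolute values of the entries of $F$, and $\one$ is the all-ones vector. Paths are self-avoiding. It is convenient to prove the positive results in the following setting.

\begin{model}[Weighted directed percolation]\label{model:directed}
Let $V$ be a finite set, and let $B$ be a $V\times V$ matrix with entries in $[0,1]$ and zero diagonal. Each arc $xy$ is open independently with probability $B(x,y)$. We write $x\to y$ if there is an open directed path from $x$ to $y$, so that $x\to x$ always, and put $\tau(x,y)=\Prob(x\to y)$.
\end{model}

If $B$ is symmetric, then $\tau$ is also the matrix of connection probabilities for undirected percolation with edge probabilities $B$. This is because a search from $x$ examines each edge in at most one direction (see \cite{McD}).

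We use the van den Berg--Kesten inequality \cite{BK} in the following form: the probability that there are pairwise arc-disjoint open paths from $x_i$ to $y_i$, for $1\le i\le j$, is at most $\prod_i\tau(x_i,y_i)$.

A graph is a \emph{$b$-expander} if every set $S$ containing at most half of its vertices has at least $b|S|$ edges leaving it. For each $\Delta\ge3$ there are $b>0$ and a sequence of $\Delta$-regular $b$-expanders with girth tending to infinity. Indeed, a random $\Delta$-regular graph is a $b$-expander with high probability \cite{Bol88}, and its girth exceeds any given constant with probability bounded away from zero \cite{Bol80}. We need the following theorem of Krivelevich, Lubetzky and Sudakov, which refines work of Alon, Benjamini and Stacey \cite{ABS}.

\begin{theorem}[\cite{KLS}]\label{thm:kls}
Let $\Gamma_N$ be $\Delta$-regular $b$-expanders with girth tending to infinity, and let $1/(\Delta-1)<p<1$. In bond percolation on $\Gamma_N$, the proportion of vertices in the largest cluster converges in probability to the probability $\zeta>0$ that a given vertex of the $\Delta$-regular tree lies in an infinite cluster.
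\end{theorem}

Our last preliminary is elementary. It allows a perturbation with entries of either sign, provided that the perturbation is small against the Green function of a slightly damped walk.

\begin{lemma}\label{lem:positive}
Let $0<\eps<1$, and let $A\ge0$ be a square matrix with $A\one\le(1-\eps)\one$. Put
\[
\theta=(1+\eps/4)^{-1},\qquad H=(I-\theta A)^{-1}=\sum_{n\ge0}\theta^nA^n .
\]
If $|F|H\le(\eps/4)H$, then $I-A-F$ is invertible, and its inverse is at least $\theta H$.
\end{lemma}

\begin{proof}
Let $K=(\eps/4)H+FH$, so that $0\le K\le(\eps/2)H$. The row sums of $\theta H$ are at most $1/(\theta^{-1}-1+\eps)=4/(5\eps)$, so those of $\theta K$ are at most $2/5$. Since $I-A=\theta^{-1}(I-\theta A)-(\eps/4)I$, we have
\[
(I-A-F)\,\theta H=I-\theta K .
\]
Hence $(I-A-F)^{-1}=\theta H\sum_{n\ge0}(\theta K)^n\ge\theta H$.
\end{proof}

\section{Subcritical percolation}\label{sec:sub}

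The aim of this section is the following theorem.

\begin{theorem}\label{thm:weighted}
Let $0<\eps<1$ and let $U$ be a finite set. Consider Model \ref{model:directed} on $U\times\{0,1\}$, in which the arcs $x^{(i)}y^{(i)}$ have probability $A(x,y)$, the two vertical arcs at $x$ have probability $d(x)$, and there are no other arcs. Suppose that, for all $x$ and $y$,
\[
d(x)+\sum_zA(x,z)\le1-\eps,\qquad A(x,y)\le10^{-8}\eps^4,\qquad d(x)\le10^{-8}\eps^4 .
\]
Then, with $\theta=(1+\eps/4)^{-1}$, for all $u,v\in U$,
\[
\Prob(u^{(0)}\to v^{(0)})-\Prob(u^{(0)}\to v^{(1)})\ge\sum_{n\ge0}\theta^{n+1}A^n(u,v).
\]
\end{theorem}

Most of the work goes into the next statement, which makes no reference to bunkbeds.

\begin{proposition}\label{prop:inverse}
In Model \ref{model:directed}, suppose that $0<\eps<1$, that $B\one\le(1-\eps)\one$, and that every entry of $B$ is at most $10^{-8}\eps^4$. Then there is a matrix $\Psi$ with $(I-B-\Psi)\tau=I$ such that
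\[
|\Psi|h\le\frac{\eps}{20}\,h\qquad\text{for every $h\ge0$ with }Bh\le\Bigl(1+\frac\eps2\Bigr)h .
\]
\end{proposition}

\subsection{The expansion}

This subsection, and the path decompositions in the next one, follow Hara and Slade \cite{HS90}; see also \cite{BCHSS}. We give the details because our graphs are directed and have no symmetry.

For $S\subseteq V$, say that $x\to y$ \emph{through $S$} if $x\to y$ and every open path from $x$ to $y$ has a vertex in $S$, possibly an endpoint. When $x\to y$, an arc is \emph{pivotal} if it lies on every open path from $x$ to $y$. All these paths traverse the pivotal arcs in the same order. Let $\cE(x,y;S)$ be the event that $x\to y$ through $S$, and that no pivotal arc $ab$ satisfies $x\to a$ through $S$. Let $C^{ab}(x)$ be the set of vertices reachable from $x$ without using the arc $ab$.

We work with functions of a pair $(x,S)$. Define
\[
f_v(x,S)=\Prob(x\to v\text{ through }S),\qquad e_y(x,S)=\Prob(\cE(x,y;S)),
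\]
and let $\cL$ be the order-preserving linear operator
\[
(\cL\varphi)(x,S)=\sum_{a,b}B(a,b)\,\Exp\Bigl[1_{\cE(x,a;S)}\;\varphi\bigl(b,C^{ab}(x)\bigr)\Bigr].
\]

\begin{lemma}\label{lem:step}
For every $v$, we have $f_v=\sum_ae_a\cdot(I+B\tau)(a,v)-\cL f_v$.
\end{lemma}

\begin{proof}
If $x\to v$ through $S$ but $\cE(x,v;S)$ fails, there is a first pivotal arc $ab$ with $x\to a$ through $S$. Fix $ab$ and write $C=C^{ab}(x)$. The arc $ab$ is pivotal for $x\to v$ exactly when $x\to a$, the arc is open, and some open path from $b$ to $v$ avoids $C$. In that case the earlier pivotal arcs are the pivotal arcs for $x\to a$. So $ab$ is the first arc described above exactly when
\begin{enumerate}
\item $\cE(x,a;S)$ occurs,
\item $ab$ is open, and
\item some open path from $b$ to $v$ avoids $C$.
\end{enumerate}
A path from $x$ to $a$, or to the tail of a pivotal arc for $x\to a$, cannot use $ab$. Thus $C$ and the event (i) are determined by the arcs other than $ab$ whose tails lie in $C$. Given $C$ and these arcs, (ii) and (iii) are independent, with probabilities $B(a,b)$ and $\tau(b,v)-f_v(b,C)$. Summing over $ab$ and adding $e_v(x,S)$ gives the result.
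\end{proof}

Note that $f_v(x,\{x\})=\tau(x,v)$, and put $\pi_N(x,y)=(\cL^Ne_y)(x,\{x\})$. Lemma \ref{lem:step} gives $0\le f_v\le\sum_ae_a\cdot(I+B\tau)(a,v)$. Iterating the lemma therefore yields
\begin{equation}\label{eq:expansion}
\Bigl|\tau-\sum_{N=0}^{n-1}(-1)^N\pi_N\,(I+B\tau)\Bigr|\le\pi_n\,(I+B\tau).
\end{equation}
The event $\cE(x,y;\{x\})$ says that $x\to y$ with no pivotal arc. By Menger's theorem there are then two arc-disjoint open paths from $x$ to $y$, so
\begin{equation}\label{eq:pizero}
\pi_0(x,x)=1,\qquad\pi_0(x,y)\le\tau(x,y)^2\quad(x\ne y).
\end{equation}

\subsection{Weighted estimates}

Assume the hypotheses of Proposition \ref{prop:inverse}, and fix $h>0$ with $Bh\le(1+\eps/2)h$. The function $h$ may grow exponentially, and the powers of $B$ need not be summable against it. However, each term of the expansion contains two routes from its first vertex to its last, and we can make each route carry the weight $g=\sqrt h$.

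Let $R=\sum_{n\ge0}B^n$ and $\tR=BR=R-I$. A union bound over paths gives $\tau\le R$. Define
\[
P(x,y)=R(x,y)\frac{g(y)}{g(x)},\qquad Q(x,y)=\tR(x,y)\frac{g(y)}{g(x)},
\]
so that $P=I+Q$, and set
\[
\kappa=10^{-8}\eps^3,\qquad X=4/\eps,\qquad\sigma=3\cdot10^{-4}\eps,\qquad\Lambda(x,y)=1_{x=y}+\kappa .
\]
Observe that $\kappa X\le\kappa X^2\le\sigma$.

\begin{lemma}\label{lem:basic}
We have $R\le\Lambda$, $R\one\le\eps^{-1}\one$, $P\one\le X\one$, and $\sum_yQ(x,y)^2\le\sigma^2$ for every $x$. Moreover, for all $x$ and $x'$,
\begin{align}
\sum_yP(x,y)P(x',y)&\le2,\label{eq:PP}\\
\sum_{y,y'}P(x,y)Q(x',y')\Lambda(y,y')&\le3\sigma,\label{eq:PQL}\\
\sum_{y,y'}P(x,y)P(x',y')\Lambda(y,y')&\le3.\label{eq:PPL}
\end{align}
\end{lemma}

\begin{proof}
The bound on $R\one$ is immediate. For $n\ge1$, every entry of $B^n$ is at most $10^{-8}\eps^4(1-\eps)^{n-1}$. Hence
\begin{equation}\label{eq:tail}
\sum_{n\ge m}B^n(x,y)\le\kappa(1-\eps)^{m-1}\qquad(m\ge1),
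\end{equation}
and in particular $R\le\Lambda$. Let $\lambda=1+\eps/2$, so that $\lambda(1-\eps)\le1-\eps/2$. By Cauchy--Schwarz,
\[
Bg\le\sqrt{(Bh)(B\one)}\le\sqrt{\lambda(1-\eps)}\,g\le(1-\eps/4)g,
\]
which gives $P\one\le X\one$.

Next, expand $\tR(x,y)^2$ as a sum over pairs of walks. Let the shorter walk carry the weight $h$, and bound the longer one by \eqref{eq:tail}. This gives
\[
\sum_y\tR(x,y)^2h(y)\le2\sum_{m\ge1}\lambda^mh(x)\,\kappa(1-\eps)^{m-1}\le\frac{6\kappa}{\eps}h(x)\le\sigma^2h(x),
\]
that is, $\sum_yQ(x,y)^2\le\sigma^2$. So the entries of $Q$ are at most $\sigma$, and Cauchy--Schwarz gives
\[
\sum_yP(x,y)Q(x',y)\le\sigma+\sigma^2\le2\sigma,\qquad\sum_yP(x,y)P(x',y)\le1+3\sigma .
\]
This proves \eqref{eq:PP}. The constant part of $\Lambda$ adds at most $\kappa X^2\le\sigma$ to either sum, which proves \eqref{eq:PQL} and \eqref{eq:PPL}.
\end{proof}

\begin{lemma}\label{lem:pi}
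For every $N\ge1$, we have $\pi_Nh\le3(24\sigma)^Nh$.
\end{lemma}

\begin{proof}
Suppose that $\cE(x,a;S)$ occurs. Let $t$ be the head of the last pivotal arc for $x\to a$, or $t=x$ if there is none. By Menger's theorem there are three arc-disjoint open paths, one from $x$ to $t$ and two from $t$ to $a$; some of them may be trivial. Each of the last two meets $S$. This is clear if there is no pivotal arc, and otherwise it holds because the tail of the last pivotal arc can be reached from $x$ while avoiding $S$. The van den Berg--Kesten inequality gives
\begin{equation}\label{eq:dia0}
e_a(x,S)\le\sum_{z\in S}\sum_tR(x,t)R(t,z)R(z,a)R(t,a).
\end{equation}
Suppose that also $x\to z'$, and let $w$ be the last vertex of an open path from $x$ to $z'$ which lies on one of the three paths. If $w$ is on one of the paths from $t$ to $a$, we choose $z\in S$ on the other. If not, then $w$ is on the path from $x$ to $t$. Hence
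\begin{equation}\label{eq:dia1}
\Prob\bigl(\cE(x,a;S),\,x\to z'\bigr)\le\sum_{z\in S}\sum_wT(x,z;w,a)R(w,z'),
\end{equation}
where
\[
T(x,z;w,a)=\sum_tR(t,z)R(z,a)\bigl[R(x,t)R(t,w)R(w,a)+R(x,w)R(w,t)R(t,a)\bigr].
\]
For $S=\{x\}$ there is no pivotal arc, and the same argument gives
\begin{equation}\label{eq:dia2}
\Prob\bigl(\cE(x,a;\{x\}),\,x\to z'\bigr)\le\sum_wR(x,a)R(x,w)R(w,a)R(w,z').
\end{equation}

Let $\varphi_N=\sum_yh(y)\,\cL^Ne_y$, so that $(\pi_Nh)(x)=\varphi_N(x,\{x\})$. Define recursively
\begin{align*}
\Phi_0(x,z)&=\sum_{t,y}R(x,t)R(t,z)R(z,y)R(t,y)h(y),\\
\Theta_N(w,a)&=\sum_{b,z}B(a,b)R(w,z)\Phi_N(b,z),\\
\Phi_{N+1}(x,z)&=\sum_{w,a}T(x,z;w,a)\Theta_N(w,a).
\end{align*}
Every vertex of $C^{ab}(x)$ is reachable from $x$. So \eqref{eq:dia0}, \eqref{eq:dia1} and induction give $\varphi_N(x,S)\le\sum_{z\in S}\Phi_N(x,z)$. Then \eqref{eq:dia2} gives, for $N\ge1$,
\begin{equation}\label{eq:top}
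(\pi_Nh)(x)\le\sum_{w,a}R(x,a)R(x,w)R(w,a)\Theta_{N-1}(w,a).
\end{equation}
Let $m_N=\max_{w,a}\Theta_N(w,a)/(g(w)g(a))$. By \eqref{eq:PPL}, the right-hand side of \eqref{eq:top} is at most $3m_{N-1}h(x)$. It therefore suffices to show that $m_N\le(24\sigma)^{N+1}$.

First, by \eqref{eq:PP} and \eqref{eq:PQL},
\[
\frac{\Theta_0(w',a')}{g(w')g(a')}=\sum_{z,t}P(w',z)Q(a',t)R(t,z)\sum_yP(z,y)P(t,y)\le6\sigma .
\]
Next, the two terms of $T$ give $\Theta_{N+1}(w',a')/(g(w')g(a'))\le m_N(\Sigma_1+\Sigma_2)$, where
\begin{align*}
\Sigma_1&=\sum_{z,t}P(w',z)Q(a',t)R(t,z)\sum_{w,a}P(z,a)P(t,w)R(w,a),\\
\Sigma_2&=\sum_{z,w}P(w',z)Q(a',w)\sum_{t,a}R(w,t)R(t,z)R(t,a)P(z,a).
\end{align*}
By \eqref{eq:PQL} and \eqref{eq:PPL}, $\Sigma_1\le9\sigma$. For $\Sigma_2$, note that $R\le\Lambda$ implies
\[
\sum_aR(t,a)P(z,a)\le P(z,t)+\kappa X\le2\qquad\text{for all }t,z.
\]
So the inner sum in $\Sigma_2$ is at most
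\[
\sum_tR(w,t)\,(1_{t=z}+\kappa)\,\bigl(P(z,t)+\kappa X\bigr)\le2R(w,z)+2\kappa+\kappa^2X/\eps\le5\Lambda(w,z).
\]
By \eqref{eq:PQL}, $\Sigma_2\le15\sigma$. Thus $m_{N+1}\le24\sigma m_N$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
Lemma \ref{lem:pi} applies to $h=\one$. Hence the series $\Pi=-I+\sum_{N\ge0}(-1)^N\pi_N$ converges, and \eqref{eq:expansion} gives
\[
\tau=(I+\Pi)(I+B\tau).
\]
By \eqref{eq:pizero} and Lemmas \ref{lem:basic} and \ref{lem:pi}, every $h>0$ with $Bh\le(1+\eps/2)h$ satisfies
\[
|\Pi|h\le\Bigl(\sigma^2+\frac{72\sigma}{1-24\sigma}\Bigr)h\le75\sigma h\le\frac\eps{40}h .
\]
So $I+\Pi$ is invertible, and $\Psi=I-(I+\Pi)^{-1}$ satisfies $(I-B-\Psi)\tau=I$ and
\[
|\Psi|h\le\sum_{n\ge1}|\Pi|^nh\le\frac\eps{20}h .
\]
If $h$ is merely nonnegative, apply this to $h+\gamma\one$ and let $\gamma\downarrow0$.
\end{proof}

\subsection{Positive results}

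\begin{proof}[Proof of Theorem \ref{thm:weighted}]
Let $B$ be the matrix of arc probabilities on $U\times\{0,1\}$, and let $\Psi$ be given by Proposition \ref{prop:inverse}. The matrices $B$ and $\tau$ are invariant under exchanging the layers, and hence so is $\Psi=I-B-\tau^{-1}$. For any invariant matrix $M$, put
\[
M^-(x,y)=M(x^{(0)},y^{(0)})-M(x^{(0)},y^{(1)}).
\]
This is the action of $M$ on antisymmetric functions, so $(M_1M_2)^-=M_1^-M_2^-$. Also $B^-=A-\operatorname{diag}(d)$. Therefore
\[
(I-A-F)\,\tau^-=I,\qquad\text{where }F=\Psi^--\operatorname{diag}(d).
\]

Let $h$ be a column of $H=(I-\theta A)^{-1}$, so that $h\ge0$ and $Ah\le(1+\eps/4)h$. Extend it to both layers by $\tilde h(x^{(i)})=h(x)$. As $d\le10^{-8}\eps^4$, we have $B\tilde h\le(1+\eps/2)\tilde h$, and so
\[
(|\Psi^-|h)(x)\le(|\Psi|\tilde h)(x^{(0)})\le\frac\eps{20}h(x).
\]
Thus $|F|H\le(\eps/4)H$. Lemma \ref{lem:positive} now gives $\tau^-\ge\theta H$, which is the assertion.
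\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}(i) and \ref{thm:lattice}]
If $p\le p_0(D)$, then $Dp\le1-\eps$ and $p\le10^{-8}\eps^4$ for some $\eps\in(0,1)$. Indeed, we may take $\eps=0.9$ if $p\le10^{-9}/D$, and $\eps=100D^{-1/4}$ otherwise. Theorem \ref{thm:main}(i) is now the case of Theorem \ref{thm:weighted} in which $A$ is $p$ times the adjacency matrix of $G$, $d\equiv p$ and $D=\Delta+1$.

For Theorem \ref{thm:lattice}, take $D=\Delta+2$. Let $G'$ be a finite subgraph of $G$ containing a path from $u$ to $v$, of length $r$ say, and let $N>n$. The reflection $j\mapsto2n+1-j$ exhibits $G'\Box\{n-N+1,\dots,n+N\}$ as two copies of $G'\Box\{n-N+1,\dots,n\}$. Here $d=p$ on the vertices at height $n$, and $d=0$ elsewhere. The vertex $(v,n+1)$ is the mirror image of $(v,n)$. By Theorem \ref{thm:weighted}, the two connection probabilities in this finite graph differ by at least $\theta(\theta p)^{r+n}$. Now let $G'\uparrow G$ and $N\to\infty$. The statement about $\Z^d=\Z^{d-1}\Box\Z$ follows by symmetry.
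\end{proof}

\section{Construction of counterexamples}\label{sec:counter}

Fix $\Delta\ge3$ and $1/(\Delta-1)<p<1$. We first find a negative gap in an idealised model with three hubs, and then approximate that model by graphs of bounded degree.

\subsection{A path with three hubs}

Let $\mu$ be a probability measure on partitions of $\{x^{(0)},x^{(1)},t\}$ which is invariant under exchanging $x^{(0)}$ and $x^{(1)}$. Write $r$ for the probability of the partition into singletons, and $s$ for that of $\{\{x^{(0)},t\},\{x^{(1)}\}\}$. Given $n\ge1$, put $k=6n$, and let $\ell(1),\dots,\ell(k)$ consist of six constant blocks of length $n$, with values
\[
1,\ 2,\ 3,\ 1,\ 3,\ 2 .
\]
This is the order in which the hub-avoiding path in Hollom's hypergraph \cite{Hol} passes the three hubs.

\begin{model}[Idealised model]\label{model:ideal}
Take a path from $u=x_1$ to $v=x_k$ through $x_2,\dots,x_{k-1}$, with $x_i$ and $x_{i+1}$ joined by a \emph{segment} of $m$ edges. Perform percolation with parameter $p$ on its bunkbed graph, omitting the vertical edges at $x_1,\dots,x_k$. Add three vertices $t_1,t_2,t_3$. Independently for each $i$, partition $\{x_i^{(0)},x_i^{(1)},t_{\ell(i)}\}$ according to $\mu$, and join the vertices that lie in the same part.
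\end{model}

\begin{proposition}\label{prop:ideal}
If $s>0$, there are $n$ and $m$ for which the gap of $u,v$ in Model \ref{model:ideal} is negative.
\end{proposition}

\begin{proof}
We begin with the mirror argument of Linusson \cite{Lin}. Call $x_i$ \emph{broken} if its two copies lie in the same part of its partition. Call a segment \emph{broken} if it has an open vertical edge, or if neither of its two copies is entirely open. If anything is broken, consider the first broken vertex or segment along the path, and exchange the layers of all edges and partitions beyond it. For a segment with an open vertical edge, we make the exchange beyond the first such edge. This is a measure-preserving involution, and it interchanges the events $u^{(0)}\lra v^{(0)}$ and $u^{(0)}\lra v^{(1)}$. So only configurations with nothing broken contribute to the gap.

The probability that a segment is unbroken and is entirely open in a specified layer, but not in the other, is $\beta=(1-p)^{m-1}p^m(1-p^m)$. The probability that it is unbroken and open in both layers is $o(\beta)$ as $m\to\infty$. Hence, for fixed $n$, the gap is $\beta^{k-1}(W+o(1))$, where $W$ is a sum over the layers $\eta_1,\dots,\eta_{k-1}$ of the open segments and over unbroken partitions.

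To compute $W$, put $\eta_0=0$, and sum also over the layer $\eta_k$ of the target with sign $(-1)^{\eta_k}$. This sign is a product of factors $-1$, one for each $i$ with $\eta_{i-1}\ne\eta_i$. Represent the open copy of the $i$th segment by a single vertex $y_i$, and put $y_0=u^{(0)}$ and $y_k=v^{(\eta_k)}$. The vertex $x_i$ then induces a partition of $\{y,y',t\}=\{y_{i-1},y_i,t_{\ell(i)}\}$, with the following signed weights:
\[
\begin{array}{c|cc|ccc}
&\multicolumn{2}{c|}{\eta_{i-1}=\eta_i}&\multicolumn{3}{c}{\eta_{i-1}\ne\eta_i}\\
\text{partition}&yy't&yy'\,|\,t&yt\,|\,y'&y\,|\,y't&y\,|\,y'\,|\,t\\\hline
\text{weight}&s&r+s&-s&-s&-r
\end{array}
\]
These weights multiply over $i$, and $W$ is the total weight of the event $y_0\lra y_k$.

A \emph{signed edge} is one that is present with weight $1$ and absent with weight $-1$. The table is $r+s$ times a signed edge $yy'$, plus $s$ times the pair of signed edges $yt$ and $ty'$. For a multigraph $Y$, write
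\[
Z(Y)=\sum_{J\subseteq E(Y)}(-1)^{|E(Y)\setminus J|}\,1\{y_0\lra y_k\text{ in }J\}.
\]
Two signed edges in series act as a single signed edge, so we may suppress $y_1,\dots,y_{k-1}$. We obtain
\[
W=\sum_{I\subseteq\{1,\dots,k\}}s^{|I|}(r+s)^{k-|I|}Z(Y_I),
\]
where, for $I=\{i_1<\dots<i_j\}$, the multigraph $Y_I$ is formed by the steps of the walk $y_0,t_{\ell(i_1)},\dots,t_{\ell(i_j)},y_k$. If $I$ has two elements in the same block, then $Y_I$ has a loop and $Z(Y_I)=0$. Therefore $W/(r+s)^k$ is a fixed polynomial of degree at most $6$ in $ns/(r+s)$. Its coefficient of degree $6$ is $Z(Y)$, where $Y$ is the walk
\[
y_0,\ t_1,\ t_2,\ t_3,\ t_1,\ t_3,\ t_2,\ y_k .
\]

The first and last edges of $Y$ must be present. The others are a single edge $t_1t_2$ and double edges $t_1t_3$ and $t_2t_3$. A signed double edge joins its ends with total weight $1-2=-1$, and fails to join them with weight $1$. The terms with $t_1t_2$ present therefore cancel, and those with $t_1t_2$ absent sum to $(-1)^3$. Thus $Z(Y)=-1$. So $W<0$ for large $n$, and we may then take $m$ large.
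\end{proof}

\subsection{Replacing the hubs by expanders}

Let $\Gamma_N$ be as in Theorem \ref{thm:kls}. In $\Gamma_N\Box K_2$, distances are measured between projections to $\Gamma_N$. A \emph{layer cluster} is a cluster formed using horizontal edges only.

\begin{lemma}\label{lem:giant}
One can select a cluster $\cG$ of percolation on $\Gamma_N\Box K_2$ so that, for a uniformly random vertex $z$,
\[
\lim_{L\to\infty}\limsup_{N\to\infty}\;\Prob\bigl(z\notin\cG\text{ and the cluster of $z$ reaches distance $L$ from }z\bigr)=0 .
\]
\end{lemma}

\begin{proof}
Let $\cG_0$ and $\cG_1$ be the largest layer clusters in the two layers, and let $\cG$ be the cluster containing $\cG_0$. Call a vertex \emph{$L$-long} if its layer cluster reaches distance $L$ from it. For large $N$ this has the same probability $\zeta_L$ as in the $\Delta$-regular tree, and $\zeta_L\downarrow\zeta$.

Being $L$-long is a local property. By Chebyshev's inequality, the proportion of $L$-long vertices in each layer therefore tends to $\zeta_L$, and the proportion of $x\in V(\Gamma_N)$ with both copies $L$-long tends to $\zeta_L^2$. By Theorem \ref{thm:kls}, the proportion of vertices in layer $i$ that are $L$-long but outside $\cG_i$ tends to $\zeta_L-\zeta$. Taking $L$ with $2(\zeta_L-\zeta)<\zeta^2$, we see that with high probability linearly many vertical edges have their ends in $\cG_0$ and $\cG_1$. These edges are independent of the layers, so $\cG_1\subseteq\cG$ with high probability.

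Now consider a vertex $z$ of the bunkbed graph of the $\Delta$-regular tree. If its cluster is infinite, then for every $j$ it is joined, within the ball of radius $j$, to a vertex at distance $j$. Given the edges of the ball, that vertex starts an infinite horizontal open path with probability bounded below, since $p(\Delta-1)>1$. By L\'evy's zero--one law, an infinite cluster almost surely contains an infinite layer cluster.

Hence for every $\gamma>0$ there is $\rho$ such that, for all large $L$, the following has probability at least $1-\gamma$: if the cluster of $z$ reaches distance $L$, then $z$ is joined to an $L$-long vertex within the ball of radius $\rho$. This event is local, so it has the same probability in $\Gamma_N\Box K_2$ for large $N$. As $\Gamma_N$ is regular, the expected number of $L$-long vertices outside $\cG_0\cup\cG_1$ within distance $\rho$ of a random $z$ is at most $2\Delta^{\rho+1}(\zeta_L-\zeta)+o(1)$. Let $N\to\infty$, then $L\to\infty$, and finally $\gamma\to0$.
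\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\mathbb T$ be the infinite tree in which a root $x$ has one neighbour $a$, and every other vertex has degree $\Delta$. Percolate on $\mathbb T\Box K_2$. Join $x^{(0)}$ to $x^{(1)}$ if they are connected, and join each of them to $t$ if its cluster is infinite. Let $\mu$ be the law of the partition so generated. It is symmetric, and $s>0$ because $1/(\Delta-1)<p<1$. Define $\mu_L$ in the same way, with `is infinite' replaced by `reaches distance $L$ from $a$', so that $\mu_L\to\mu$. Fix $n$ and $m$ as in Proposition \ref{prop:ideal}, and let $-c<0$ be the resulting gap.

Take the path of Model \ref{model:ideal} and three disjoint copies of $\Gamma_N$. Independently for each $i\le k$, choose a uniformly random ordered edge $a_ib_i$ in the copy numbered $\ell(i)$. Delete this edge, and add the edge $a_ix_i$. Call the resulting graph $G_N$. For fixed $L$, with probability $1-o(1)$ the balls of radius $L+1$ about the $a_i$ are disjoint trees. In that case $G_N$ has maximum degree at most $\Delta$.

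Percolation after deleting the chosen edges is percolation conditioned on their $2k$ copies being closed. This conditioning increases probabilities by a factor of at most $(1-p)^{-2k}$, which does not depend on $N$ or $L$. So Lemma \ref{lem:giant} shows that the following holds, except with a probability that tends to zero as $N\to\infty$ and then $L\to\infty$: within the bunkbed graph of each expander, all the vertices $a_i^{(j)}$ whose clusters reach distance $L$ lie in one cluster.

On this event, consider the connections among the vertices $x_i^{(j)}$ made by the expanders, the edges $a_i^{(j)}x_i^{(j)}$, and the vertical edges at the $x_i$. They are exactly the connections obtained by keeping only the $k$ disjoint balls of radius $L$, and joining the boundary of the $i$th ball to $t_{\ell(i)}$. This is Model \ref{model:ideal} with the measure $\mu_L$.

It follows that the expected gap of $u,v$ in $G_N$ tends to $-c$. Gaps lie in $[-1,1]$, and the degree bound holds with probability $1-o(1)$. So for large $N$, some outcome $G_N$ has maximum degree at most $\Delta$ and a negative gap.
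\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem \ref{thm:main} leaves a window of relative width $O(\Delta^{-1/4})$. We have no reason to think that this exponent is correct, and for small $\Delta$ the two parts of the theorem are far apart.

\begin{question}
Does $\BBC(G,p)$ hold whenever $G$ has maximum degree $\Delta$ and $p\le1/\Delta$?
\end{question}

Our positive result uses the fact that vertical edges are unlikely to be open. It does not cover the variant, used in \cite{Hol,GPZ}, in which a prescribed set of vertical edges is always open. Of the three generalisations refuted in \cite{Hol}, Theorem \ref{thm:weighted} covers only digraphs.

\begin{question}
Is there an absolute constant $c>0$ such that the variant with prescribed vertical edges holds whenever $\Delta p\le c$? Do the site and hypergraph versions have sharp thresholds?
\end{question}

On $\Z^d$, our argument gives up a factor $\theta$ at each step of the walk in order to absorb the terms of unknown sign. At the critical point there is no exponential decay to pay for this, so a further idea is needed.

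\begin{question}
For large $d$, is $\Prob(0\lra x)$ decreasing in each $|x_i|$ for all $p\le p_c(\Z^d)$?
\end{question}

Finally, the gaps in our counterexamples, like that in \cite{GPZ}, are extremely small. We have been unable to decide whether a large violation is possible.

\begin{question}
Is there an absolute constant $C$ such that $\Prob(u^{(0)}\lra v^{(1)})\le C\,\Prob(u^{(0)}\lra v^{(0)})$ for all $G$, $p$, $u$ and $v$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ABS} N.~Alon, I.~Benjamini and A.~Stacey, Percolation on finite graphs and isoperimetric inequalities, \emph{Ann. Probab.} 32 (2004), 1727--1745.

\bibitem{ALR} A.~Ayyer, S.~Linusson and M.~Ravichandran, The bunkbed problem and the random cluster model, arXiv:2509.18788.

\bibitem{BKa} J.~van den Berg and J.~Kahn, A correlation inequality for connection events in percolation, \emph{Ann. Probab.} 29 (2001), 123--126.

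\bibitem{BK} J.~van den Berg and H.~Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} 22 (1985), 556--569.

\bibitem{Bol80} B.~Bollob\'as, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, \emph{European J. Combin.} 1 (1980), 311--316.

\bibitem{Bol88} B.~Bollob\'as, The isoperimetric number of random regular graphs, \emph{European J. Combin.} 9 (1988), 241--244.

\bibitem{BCHSS} C.~Borgs, J.~Chayes, R.~van der Hofstad, G.~Slade and J.~Spencer, Random subgraphs of finite graphs: II. The lace expansion and the triangle condition, \emph{Ann. Probab.} 33 (2005), 1886--1944.

\bibitem{CL} A.~M.~Campos and B.~N.~B.~de Lima, The probability of connection between two vertices cannot be monotone with the distance for Bernoulli percolation on transitive graphs, arXiv:2601.00291.

\bibitem{GPZ} N.~Gladkov, I.~Pak and A.~Zimin, The bunkbed conjecture is false, arXiv:2410.02545.

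\bibitem{Hag} O.~H\"aggstr\"om, Probability on bunkbed graphs, \emph{Proceedings of FPSAC}, 2003.

\bibitem{HS90} T.~Hara and G.~Slade, Mean-field critical behaviour for percolation in high dimensions, \emph{Comm. Math. Phys.} 128 (1990), 333--391.

\bibitem{HS95} T.~Hara and G.~Slade, The self-avoiding-walk and percolation critical points in high dimensions, \emph{Combin. Probab. Comput.} 4 (1995), 197--215.

\bibitem{HL} P.~van Hintum and P.~Lammers, The bunkbed conjecture on the complete graph, \emph{European J. Combin.} 76 (2019), 175--177.

\bibitem{Hol1} L.~Hollom, A new proof of the bunkbed conjecture in the $p\uparrow1$ limit, arXiv:2302.00031.

\bibitem{Hol} L.~Hollom, The bunkbed conjecture is not robust to generalisation, arXiv:2406.01790.

\bibitem{HKN} T.~Hutchcroft, A.~Kent and P.~Nizi\'c-Nikolac, The bunkbed conjecture holds in the $p\uparrow1$ limit, arXiv:2110.00282.

\bibitem{KR} P.~K\"onig and T.~Richthammer, Monotonicity properties for Bernoulli percolation on layered graphs -- a Markov chain approach, preprint, 2022.

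\bibitem{KLS} M.~Krivelevich, E.~Lubetzky and B.~Sudakov, Asymptotics in percolation on high-girth expanders, \emph{Random Structures Algorithms} 56 (2020), 927--947.

\bibitem{LPS} B.~N.~B.~de Lima, A.~Procacci and R.~Sanchis, A remark on monotonicity in Bernoulli bond percolation, \emph{J. Stat. Phys.} 160 (2015), 1244--1248.

\bibitem{Lin} S.~Linusson, On percolation and the bunkbed conjecture, \emph{Combin. Probab. Comput.} 20 (2011), 103--117.

\bibitem{McD} C.~McDiarmid, General percolation and random graphs, \emph{Adv. in Appl. Probab.} 13 (1981), 40--60.

\bibitem{MMS} A.~Messager and S.~Miracle-Sol\'e, Correlation functions and boundary conditions in the Ising ferromagnet, \emph{J. Stat. Phys.} 17 (1977), 245--262.

\bibitem{Ric} T.~Richthammer, Bunkbed conjecture for complete bipartite graphs and related classes of graphs, arXiv:2204.12931.

\end{thebibliography}

\end{document}
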